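\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}

\def\CC{\mathbb{C}}
\def\PP{\mathbb{P}}
\def\cO{\mathcal{O}}
\def\cL{\mathcal{L}}
\def\cI{\mathcal{I}}
\def\Diff{\mathrm{Diff}}
\def\be{\begin{equation}}
\def\ee{\end{equation}}

\begin{document}

\title[The nonlinear Riemann--Hilbert problem]{The nonlinear Riemann--Hilbert problem in several variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $D$ be a hypersurface in a complex manifold $X$. The nonlinear Riemann--Hilbert problem asks whether a given representation of $\pi_1(X\setminus D)$ by germs of biholomorphisms of $(\CC^n,0)$ is the holonomy of an integrable system with logarithmic poles along $D$. It is shown that for $D$ with normal crossings such a system always exists, and is unique when its exponents are placed in the strip $-1\le\Re\lambda<0$. This is a nonlinear form of Deligne's extension theorem. For $D$ with arbitrary singularities in a compact manifold, the problem is solvable exactly when the linearized problem is. No condition on resonances or small denominators is needed.
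\end{abstract}

\maketitle

\section{Introduction}

\subsection{Setting.}\label{Setting}

Let $X$ be a connected complex manifold of dimension $m$, let $D\subset X$ be a reduced hypersurface, and let $\Sigma$ be the singular set of $D$. We consider integrable Pfaffian systems which, locally on $X$, have the form
\be\label{sys}
dz=\omega(x,z)=\sum_{k\ge1}\omega_k(x,z)\qquad (x\in X,\ z\in\CC^n).
\ee
Here $\omega_k$ is a homogeneous polynomial map of degree $k$ in $z$, whose coefficients are $1$-forms in $x$. These forms are holomorphic outside $D$ and {\em logarithmic}: near a smooth point of $D=\{t=0\}$ they can be written $a\,dt/t+\eta$ with $a,\eta$ holomorphic. If $f$ is a reduced local equation of $D$, then $f\omega$ has holomorphic coefficients by Hartogs' theorem. We require that $f\omega$ converge. A series in $z$ is said to {\em converge over $U$} if, over each compact subset of $U$, it converges uniformly for small $z$.

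The variable $z$ is called a {\em chart}. The charts over an open cover of $X$ are related by a cocycle of convergent invertible changes $z_a=g_{ab}(x,z_b)$ with $g_{ab}(x,0)=0$. They define a {\em bundle}, that is, the germ of a manifold fibred over $X$ along the section $z=0$. A bundle with compatible equations (\ref{sys}) is a {\em logarithmic system} of rank $n$. Its linear part $dz=\omega_1$ is a flat connection on a vector bundle. The eigenvalues of the residue of $\omega_1$ are constant along each irreducible component of $D$, and are called the {\em exponents}.

Over $X\setminus D$ there are {\em flat charts} $c$, in which the system reads $dc=0$. Their transitions are locally constant and define, up to conjugation, the holonomy representation
$$\rho:\pi_1(X\setminus D)\longrightarrow\Diff(\CC^n,0)$$
into the group of germs of biholomorphisms. Our convention is that $t\,dz/dt=\lambda z$ has holonomy $z\mapsto e^{2\pi i\lambda}z$.

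Conversely, every $\rho$ defines a system $\cL_\rho$ over $X\setminus D$. An {\em extension} of $\rho$ is a logarithmic system over $X$, together with an isomorphism with $\cL_\rho$ over $X\setminus D$. The problem is to decide which $\rho$ have an extension.

\subsection{Motivation.}

For linear $\rho$ this is Hilbert's twenty-first problem in the form treated by R\"ohrl \cite{Rohrl} and Deligne \cite{Deligne}, where the bundle is not required to be trivial. The nonlinear problem was studied on the Riemann sphere by Ilyashenko \cite{Ily}.

In several variables the question comes from singular foliations. After reduction of singularities \cite{CC}, an invariant component of the exceptional divisor, with a normal crossing hypersurface removed, is a leaf. Its holonomy is a basic invariant, and one wants to know which representations can occur. The simplest case is $X=(\CC^2,0)$, $D=\{t_1t_2=0\}$, $n=1$, where $\rho$ is a pair of commuting germs. Even here no general realization theorem seems to be known, since commuting germs need not have a convergent normal form \cite{PM}.

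\subsection{Earlier results: linear systems, and nonlinear systems in one variable.}\label{Prior}

\subsubsection{Linear systems.}
The model for our results is the following theorem of \cite{Deligne}.

\begin{Theorem}\label{Del}
Let $D$ have normal crossings and let $a$ be real. Every linear representation of $\pi_1(X\setminus D)$ has a unique linear extension whose exponents satisfy $a\le\Re\lambda<a+1$.
\end{Theorem}

For connections with other finite-dimensional structure groups see \cite{Bischoff}.

\subsubsection{One independent variable.}
Let $X$ be a disk and $D$ a point. For $n=1$ and a negative exponent, Mattei and Moussu \cite{MM} proved that the holonomy determines the system. Its realization is due to Martinet and Ramis \cite{MR} in the resonant case, and to P\'erez-Marco and Yoccoz \cite{PMY} in general.

The closest earlier work is that of Rib\'on and Rosas \cite{RR}. They realize every germ of $\Diff(\CC^n,0)$ as the holonomy of a saddle, and study when the linear part of the saddle can be prescribed. On $\PP^1$, Lins Neto \cite{LN} realized groups generated by linearizable germs as projective holonomy groups of foliations of $(\CC^2,0)$.

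\subsubsection{Several independent variables.}
Resonant simple singularities of codimension one foliations are classified in \cite{CM} by reduction to dimension two. The structure of representations of quasi-projective groups in $\Diff(\CC,0)$ is studied in \cite{CLPT}. None of the results of \S\ref{Prior} is used in the proofs below.

\section{Main Results.}

The problem splits into a formal part and a question of convergence. Theorem~\ref{Conv} settles convergence for every $D$. Theorems~\ref{NC} and \ref{Arb} then produce the extension, for normal crossings and for arbitrary singularities respectively. Theorem~\ref{Alg} puts the result in algebraic form.

\subsection{Setting.}

Formal bundles and formal systems are defined as in \S\ref{Setting}, without convergence in $z$. The coefficients are still holomorphic functions, or logarithmic forms, in $x$. A {\em formal extension} of $\rho$ is a formal logarithmic system over $X$ with a formal isomorphism with $\cL_\rho$ over $X\setminus D$. It {\em converges} if it comes from an extension. The representation $\rho$ itself always takes values in convergent germs.

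A {\em morphism} of systems is a fibre map $z=\phi(x,\zeta)$, with $\phi(x,0)=0$, which takes solutions to solutions. The ranks may differ. Morphisms over $X\setminus D$ correspond to germs which intertwine the holonomies. Uniqueness of an extension is understood up to an isomorphism which is the identity on $\cL_\rho$.

The substitution $z=f^Nw$ turns a vector bundle $E$ with logarithmic connection into $E(-ND)$, and lowers all exponents by $N$. The irreducible components of $D$ are denoted by $D_j$.

\subsection{Convergence of formal extensions.}

\begin{Theorem}\label{Conv}
Let $D$ be arbitrary. A formal extension of $\rho$ converges if it converges near every smooth point of $D$. This is the case if all its exponents have negative real parts.
\end{Theorem}

Thus, when a linear part with such exponents is prescribed, the only obstructions are formal.

\subsection{Normal crossings.}

\begin{Theorem}\label{NC}
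Let $D$ have normal crossings, and choose a real number $a_j\le-1$ for each $D_j$. Every representation $\rho:\pi_1(X\setminus D)\to\Diff(\CC^n,0)$ has a unique extension whose exponents along $D_j$ satisfy
\be\label{strip}
a_j\le\Re\lambda<a_j+1 .
\ee
Every morphism over $X\setminus D$ between two such systems extends to $X$.
\end{Theorem}

Holonomy is therefore an equivalence between these systems and actions of $\pi_1(X\setminus D)$ on germs $(\CC^n,0)$. The bound $a_j\le-1$ is optimal, see \S\ref{AppStrip}. Taking for $X$ a small polydisk and $n=1$ gives the following.

\begin{Corollary}\label{Corner}
Fix $\lambda_1,\dots,\lambda_r$ with negative real parts. Consider the germs at $0\in\CC^{r+1}$ of integrable equations
\be\label{corner}
\frac{dz}{z}=\sum_{j=1}^r\big(\lambda_j+b_j(t,z)\big)\frac{dt_j}{t_j},\qquad b_j\ \mbox{holomorphic},\quad b_j(0)=0,
\ee
up to convergent changes of chart. They correspond bijectively to the conjugacy classes of $r$-tuples of commuting germs in $\Diff(\CC,0)$ with multipliers $e^{2\pi i\lambda_1},\dots,e^{2\pi i\lambda_r}$.
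\end{Corollary}

For example, there are nonlinearizable germs with irrational rotation number and uncountable centralizer \cite{PM}. The multiplier embeds such a centralizer in the circle. Hence for every $r$ there are nonlinearizable equations (\ref{corner}) with $1,\lambda_1,\dots,\lambda_r$ real and rationally independent.

\subsection{Arbitrary singularities.}

Let $\rho_1$ denote the linear part of $\rho$.

\begin{Theorem}\label{Arb}
Let $D$ be arbitrary.

(i) Let $n=1$. For each $D_j$ choose $\lambda_j$ with $\Re\lambda_j<0$ such that $e^{2\pi i\lambda_j}$ is the multiplier of the holonomy around $D_j$. Then $\rho$ has a unique extension with exponents $\lambda_j$.

(ii) Suppose that $\rho_1$ has a linear extension $E$, and let $X'\subset X$ be open and relatively compact. For all large $N$, $\rho$ has over $X'$ a unique extension with linear part $E(-ND)$.

(iii) If $X$ is compact, then $\rho$ has an extension if and only if $\rho_1$ has a linear extension. This always holds if $m\le2$.
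\end{Theorem}

The strip (\ref{strip}) cannot be prescribed for general $D$: Theorem~\ref{NC} fails already for three concurrent lines, see \S\ref{AppLines}.

\subsection{Projective manifolds.}

\begin{Theorem}\label{Alg}
Let $X$ be projective, and let $D$ contain the support of an ample effective divisor. If $\rho$ has an extension, then it has one defined on a neighborhood of the zero section of an algebraic vector bundle. In linear algebraic charts of this bundle all the $\omega_k$ have rational coefficients.
\end{Theorem}

The same argument gives a realization theorem of Lins Neto's type in every dimension.

\begin{Corollary}\label{Proj}
Let $X=\PP^m$ and $n=1$. Let $\lambda_j$ be as in Theorem~\ref{Arb}(i), with $\sum_j\lambda_j\deg D_j=-1$. There is a germ of codimension one foliation at $0\in\CC^{m+1}$ such that, after blowing up the origin, $\PP^m\setminus D$ is a leaf with holonomy $\rho$.
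\end{Corollary}

\subsubsection{Comments regarding the proofs.}

{\em (i)} The holonomy is never put in a convergent normal form, so no small denominators appear. At a smooth point of $D$ the formal system is truncated at a high order. The resulting error in the holonomy decays when it is transported toward $D$, and a correction removes it. Gluing a model and then restoring the complex structure is the method of \cite{PMY,RR}, and \S\ref{smooth} is a variant of their constructions. The correction is found here from an integral equation of the type used in \cite{NW}. Lemma~\ref{Morph} is a version of the Mattei--Moussu theorem; arguments through Taylor coefficients appear in \cite{DL,Chaves}. For $K=\PP^1$, Lemma~\ref{Triv} is a case of Kodaira's theorem \cite{Kod}.

{\em (ii)} The new difficulty is the passage across $\Sigma$, since bundles need not extend across codimension two. In \S\ref{sing} we construct a formal chart which is canonical on each member of a family of disks. It converges on the disks which miss $\Sigma$, and the maximum principle does the rest.

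{\em (iii)} As in Deligne's theorem, the bundle is in general nontrivial. Nothing is claimed about the problem on the trivial bundle.

\section{Proofs.}

Terms of degree at least $k$ in the fibre variable are denoted by $O(k)$. The classical theorems which are used are stated in \S\ref{AppClass}.

\subsection{Preliminary results.}

\subsubsection{Good charts.}\label{good}

\begin{Lemma}\label{Max}
Let $Z$ be a nowhere dense analytic subset of $U$. A series with coefficients holomorphic on $U$ which converges over $U\setminus Z$ converges over $U$.
\end{Lemma}

\begin{proof}
Around a point of $Z$ choose coordinates $(t,s)\in\CC\times\CC^{m-1}$ such that a set $\{|t|=r,\ |s|\le r'\}$ misses $Z$. On this compact set the coefficients of degree $k$ are bounded by $C^k$. By the maximum principle the same bound holds for $|t|\le r$, $|s|\le r'$.
\end{proof}

Call a chart of a formal extension {\em good} if, outside $D$, the flat charts of $\cL_\rho$ are convergent series in it. By Lemma~\ref{Max}, the transition between two good charts converges, and so does $f\omega$ in a good chart. Hence a formal extension converges if and only if there is a good chart near every point.

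\subsubsection{Smooth points of $D$.}\label{product}

Take coordinates $(t,s)$ on a polydisk in which $D=\{t=0\}$. A formal system reads $dz=v\,dt/t+\sum u_i\,ds_i$. The equations $\partial_{s_i}\Phi=u_i(t,s,\Phi)$, $\Phi|_{s=0}=\zeta$, are compatible and are linear in each degree. They have a formal solution $\Phi(t,s,\zeta)$ with coefficients holomorphic on the polydisk. In the chart $\zeta$, defined by $z=\Phi$, there are no terms in $ds_i$. By integrability the remaining term does not depend on $s$. So we may assume that the system is
\be\label{ode}
t\,\frac{dz}{dt}=v(t,z).
\ee
Flat charts, and morphisms between two systems of this form, are then independent of $s$ as well.

\subsubsection{Extension of morphisms.}

\begin{Lemma}\label{Morph}
Let $z=\phi(x,\zeta)$ be a formal morphism over $U\setminus D$ between two formal logarithmic systems over $U$. Suppose that its terms of degree at most $k$ extend holomorphically to $U$ (here $k\ge0$). Suppose also that along each component of $D$
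\be\label{nonres}
\Re\,(\lambda-\tilde\lambda_1-\dots-\tilde\lambda_l)>-1\qquad\mbox{for all }l>k,
\ee
for every exponent $\lambda$ of the target and all exponents $\tilde\lambda_i$ of the source. Then all the coefficients of $\phi$ extend holomorphically to $U$.
\end{Lemma}

\begin{proof}
By Hartogs' theorem it suffices to work near a smooth point of $D$, with both systems in the form (\ref{ode}). Let their right-hand sides be $v$ and $\tilde v$, with linear parts $\Lambda(t)z$ and $\tilde\Lambda(t)\zeta$. Then $t\partial_t\phi+\partial_\zeta\phi\,\tilde v=v(t,\phi)$. In degree $l$ this is
$$t\,\partial_t\phi_l=K_l(t)\phi_l+R_l,\qquad K_l(t)\psi=\Lambda(t)\psi-\partial_\zeta\psi\,\tilde\Lambda(t)\zeta ,$$
where $R_l$ is polynomial in $\phi_1,\dots,\phi_{l-1}$ and in the coefficients of $v,\tilde v$. By induction on $l>k$, $R_l$ is holomorphic at $t=0$.

The equation is Fuchsian, so its single-valued solution $\phi_l$ is meromorphic. A pole of order $p\ge1$ would make $-p$ an eigenvalue of $K_l(0)$. These eigenvalues are the numbers $\lambda-\tilde\lambda_1-\dots-\tilde\lambda_l$, so (\ref{nonres}) excludes a pole.
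\end{proof}

\subsubsection{An integral equation.}

\begin{Lemma}\label{Dbar}
Let $\mu(t,s,w)$ be continuous on $\CC\times S\times\{|w|<r\}$, where $S$ is a polydisk or a point. Assume that $\mu$ is holomorphic in $(s,w)$, vanishes for $|t|\ge R$, and satisfies $|\mu|\le C|w|^l$ with $l\ge2$. Then there is a continuous function $\phi(t,s,\zeta)$ on some $\CC\times S\times\{|\zeta|<r'\}$, holomorphic in $(s,\zeta)$, such that
$$\partial_{\bar t}\phi=\mu(t,s,\phi),\qquad|\phi-\zeta|\le C'|\zeta|^l .$$
Suppose moreover that, for $t$ in an open set, $\mu=-(\partial_wP)^{-1}\partial_{\bar t}P$ with $P(t,s,w)$ smooth and holomorphic in $(s,w)$. Then $P(t,s,\phi)$ is holomorphic there.
\end{Lemma}

\begin{proof}
Let $Tu(t)=\frac1\pi\int u(\xi)(t-\xi)^{-1}dA(\xi)$. If $u$ is bounded and supported in $|t|\le R$, then $Tu$ is H\"older continuous, $\|Tu\|_\infty\le2R\|u\|_\infty$, and $\partial_{\bar t}Tu=u$.

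By Cauchy's estimates the Lipschitz constant of $\mu$ on $|w|\le2|\zeta|$ is at most a constant times $|\zeta|$. So for small $\zeta$ the map $\phi\mapsto\zeta+T\mu(\cdot,s,\phi)$ is a contraction of the ball $\|\phi-\zeta\|_\infty\le|\zeta|$ in the space of bounded continuous functions of $t$. The iterates are holomorphic in $(s,\zeta)$ and converge uniformly. The equation and the bound follow.

Where $\mu$ is smooth, $\mu(\cdot,s,\phi)$ is H\"older continuous, so $\phi$ is of class $C^1$ in $t$. The chain rule then gives $\partial_{\bar t}[P(t,s,\phi)]=0$.
\end{proof}

\begin{Lemma}\label{Triv}
Let $K$ be a circle in $\CC$, or $K=\PP^1$. Consider a convergent bundle near $K\times\{s_0\}$ whose charts satisfy $z_a=z_b+O(2)$. It has a convergent chart $\zeta=z_a+O(2)$ over a whole neighborhood of $K\times\{s_0\}$.
\end{Lemma}

\begin{proof}
Take finitely many charts over sets $V_a\times S$, where the $V_a$ cover $K$ and $S$ is a small polydisk around $s_0$. Let $\chi_a(t)$ be a smooth partition of unity near $K$, subordinate to the $V_a$. If $K=\PP^1$, take one $\chi_a$ equal to $1$ near $\infty$.

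Put $w=\sum\chi_az_a$. Inverting, $z_a=P_a(t,s,w)=w+O(2)$, with $P_a$ smooth and holomorphic in $(s,w)$. Since $P_a=g_{ab}\circ P_b$ with $g_{ab}$ holomorphic, the function $\mu=-(\partial_wP_a)^{-1}\partial_{\bar t}P_a$ does not depend on $a$. If $K=\PP^1$ it vanishes near $\infty$. If $K$ is a circle, multiply it by a cutoff equal to $1$ near $K$.

After shrinking $S$, Lemma~\ref{Dbar} applies with $l=2$. The maps $z_a=P_a(t,s,\phi(t,s,\zeta))$ are holomorphic near $K\times\{s_0\}$, including at $\infty$, where they are bounded. They are compatible with the transitions, so they define the chart $\zeta$.
\end{proof}

\subsection{Proof of Theorem \ref{Conv}.}

\subsubsection{Convergence at smooth points.}\label{smooth}

Consider a formal extension in the form (\ref{ode}), and suppose that the eigenvalues of $\Lambda=\partial_zv(0,0)$ have negative real parts. Put $t=e^\tau$. A flat chart of $\cL_\rho$ is a formal first integral $\hat c_\tau(z)$ which satisfies
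\be\label{monod}
\hat c_{\tau+2\pi i}=h\circ\hat c_\tau ,
\ee
where $h$ is a {\em convergent} germ. We look for a chart in which $\hat c$ converges.

\medskip
\noindent{\em I. The truncated system.}
Choose a Hermitian norm and $\epsilon>0$ with $\Re\langle\Lambda z,z\rangle\le-3\epsilon|z|^2$. Put $M=\|\Lambda\|+2\epsilon$ and fix $k$ with
\be\label{choicek}
\epsilon(k+1)\ge M+2 .
\ee
Let $v^0$ be the Taylor polynomial of $v$ of degree $k$ in $z$. After rescaling $t$, the coefficients of $v$ are holomorphic for $|t|<2$, and $\|\partial_zv^0-\Lambda\|\le2\epsilon$ for $|t|\le1$, $|z|\le r_0$, with some $r_0>0$. In this region $v^0$ is $M$-Lipschitz in $z$, and $\Re\langle v^0,z\rangle\le-\epsilon|z|^2$.

Let $\Re\tau<0$ and $|\Im\tau|<3\pi$. Solve $dz/d\tau=v^0(e^\tau,z)$ with initial value $w$ at $\tau$, along the path which goes horizontally to $i\Im\tau$ and then vertically to $0$. Denote the final value by $\Psi_\tau(w)$. For $|w|\le r_1:=e^{-3\pi M}r_0/2$ the solution stays in $|z|\le r_0/2$, and
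\be\label{decay}
|\Psi_\tau(w)|\le C|t|^\epsilon|w| .
\ee
Here and below, constants do not depend on $\tau$. The germs $\Psi_\tau$ form a first integral of the truncated system. By periodicity, $\Psi_{\tau+2\pi i}=h_0\circ\Psi_\tau$ for a convergent germ $h_0$.

Let $Q$ be the Taylor polynomial of degree $k$ of $\hat c_0$. Replacing the flat chart $\hat c$ by $Q^{-1}\circ\hat c$, and $h$ by its conjugate, we get $\hat c_\tau=\Psi_\tau+O(k+1)$. Hence the convergent germ $q=h_0^{-1}\circ h$ satisfies $q(z)=z+O(k+1)$.

\medskip
\noindent{\em II. The error in the holonomy.}
Follow the same path backward, starting from $q(\Psi_\tau(w))$ instead of $\Psi_\tau(w)$. The path has length at most $|\Re\tau|+3\pi$. By Gronwall's inequality, (\ref{decay}) and (\ref{choicek}), the distance between the two solutions is at most
$$C|t|^{-M}|\Psi_\tau(w)|^{k+1}\le C'|t|^2|w|^{k+1}$$
as long as the new solution stays in $|z|\le r_0$. It therefore does stay there if $|w|\le r_2$, for a small $r_2$ independent of $\tau$. Thus $g_\tau=\Psi_\tau^{-1}\circ q\circ\Psi_\tau$ is holomorphic in $(\tau,w)$ for $|w|<r_2$, and
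\be\label{gtau}
|g_\tau(w)-w|\le C'|t|^2|w|^{k+1},\qquad\Psi_{\tau+2\pi i}\circ g_\tau=h\circ\Psi_\tau .
\ee
The second relation is an identity of germs.

\medskip
\noindent{\em III. The correction.}
Let $\chi$ be a smooth function equal to $0$ on $(-\infty,2]$ and to $1$ on $[4,\infty)$. For $\Re\tau<0$ and $-1<\Im\tau<2\pi+1$ put
$$P_\tau(w)=w+\chi(\Im\tau)\,\big(g_{\tau-2\pi i}(w)-w\big).$$
Then $P_{\tau+2\pi i}=g_\tau\circ P_\tau$ for $|\Im\tau|<1$.

The function $\mu=-(\partial_wP)^{-1}\partial_{\bar t}P$ vanishes unless $2\le\Im\tau\le4$, so it is a single-valued function of $t$. By (\ref{gtau}), $|\mu|\le C|t|\,|w|^{k+1}$ for small $w$, so $\mu$ is continuous at $t=0$. Multiply $\mu$ by a cutoff supported in $|t|<1$ and equal to $1$ on $|t|\le1/2$, and apply Lemma~\ref{Dbar}. The function $F_\tau(\zeta)=P_\tau(\phi(e^\tau,\zeta))$ is holomorphic for $\Re\tau<-1$, $-1<\Im\tau<2\pi+1$, $|\zeta|<r_3$. It satisfies
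\be\label{Ftau}
|F_\tau(\zeta)-\zeta|\le C|\zeta|^{k+1},\qquad F_{\tau+2\pi i}=g_\tau\circ F_\tau\quad(|\Im\tau|<1).
\ee

\medskip
\noindent{\em IV. The good chart.}
Put $c_\tau=\Psi_\tau\circ F_\tau$. By (\ref{gtau}) and (\ref{Ftau}), $c_{\tau+2\pi i}=h\circ c_\tau$. Moreover, $c$ is a first integral of $t\,d\zeta/dt=\tilde v(t,\zeta)$, where
$$\tilde v=-(\partial_\zeta c)^{-1}\partial_\tau c=(\partial_\zeta F)^{-1}\big(v^0(t,F)-\partial_\tau F\big).$$
The first expression shows that $\tilde v$ is $2\pi i$-periodic in $\tau$. The second, with (\ref{Ftau}) and Cauchy's estimates, shows that $\tilde v$ is bounded as $t\to0$ and that $\tilde v=v+O(k+1)$. So $\tilde v$ is holomorphic at $t=0$, and has the same exponents as $v$.

By (\ref{monod}), the formal morphism $z=\hat c_\tau^{-1}\circ c_\tau(\zeta)=\zeta+O(k+1)$ is single-valued on a punctured disk. For $l>k$ the left side of (\ref{nonres}) is at least $3\epsilon l-M>0$. By Lemma~\ref{Morph} the morphism extends to $t=0$. Thus $\zeta$ is a chart of the formal extension. In it the flat chart is the convergent series $c_\tau(\zeta)$, so $\zeta$ is good. This proves the second assertion of the theorem.

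\subsubsection{Convergence at singular points.}\label{sing}

Assume that there are good charts near all points outside $\Sigma$. Let $x_0\in\Sigma$, and let $z$ be a formal chart near $x_0$. After linear changes, the good charts near $x_0$ have the form $z+O(2)$.

Choose coordinates $(t,s)$ centered at $x_0$ such that $x_0$ is isolated in $\Sigma\cap\{s=0\}$. Apply Lemma~\ref{Triv} to a small circle in the line $s=0$. We obtain an annulus $A=\{R_1<|t|<R_2\}$ and a polydisk $S$ such that $A\times S$ misses $\Sigma$ and carries a good chart $w=z+O(2)$. The part of $\Sigma$ in $\{|t|<R_2\}\times S$ projects properly onto an analytic subset $Z\subset S$. Since $\dim\Sigma\le m-2$, the set $Z$ is nowhere dense.

Glue the formal bundle over $\{|t|<R_2\}\times S$ to the trivial bundle with chart $w$ over $\{R_1<|t|\le\infty\}\times S$. The result is a formal bundle over $\PP^1\times S$. Over $\PP^1\times(S\setminus Z)$ the good charts and $w$ make it a convergent bundle.

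This formal bundle has a global chart $\zeta=z+O(2)$ which equals $w$ at $t=\infty$. Indeed, suppose that $w=z+u_l+O(l+1)$ over $A\times S$, with $u_l$ homogeneous of degree $l$. Split the Laurent series in $t$ as $u_l=u_l^++u_l^-$, where $u_l^-$ contains the negative powers. Replace $z$ by $z+u_l^+(z)$ and $w$ by $w-u_l^-(w)$. The new charts agree up to $O(l+1)$, and in the limit they agree.

The chart $\zeta$ is unique, also over $\PP^1\times S'$ for any open $S'\subset S$. This is because the transition between two global charts has coefficients which are holomorphic on $\PP^1$, hence independent of $t$.

Let $s_0\in S\setminus Z$. Lemma~\ref{Triv} gives a convergent global chart over $\PP^1\times S'$, with $S'$ a neighborhood of $s_0$. Composing it with a convergent change independent of $t$, we can make it equal to $w$ at $t=\infty$. By uniqueness it is $\zeta$. Hence $\zeta$ is good over $\{|t|<R_2\}\times(S\setminus Z)$.

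Finally, take a flat chart over an open subset of $(\{|t|<R_2\}\times S)\setminus D$. As a series in $\zeta$ it has holomorphic coefficients, and it converges where $s\notin Z$. By Lemma~\ref{Max} it converges everywhere. So $\zeta$ is a good chart near $x_0$, and Theorem~\ref{Conv} is proved. \qed

\subsection{Proof of Theorem \ref{NC}.}

\subsubsection{Morphisms and uniqueness.}\label{uniq}

If all exponents along $D_j$ satisfy (\ref{strip}), then for $l\ge1$
\be\label{ineq}
\Re\,(\lambda-\tilde\lambda_1-\dots-\tilde\lambda_l)>a_j-l(a_j+1)\ge-1,
\ee
because $a_j+1\le0$. By Lemma~\ref{Morph} with $k=0$, every formal morphism over $X\setminus D$ extends to $X$. By Lemma~\ref{Max} the extension converges if the two systems and the morphism converge.

Applied to the identity of $\cL_\rho$ in both directions, this proves uniqueness. It also shows that local formal extensions satisfying (\ref{strip}) glue together. By Theorem~\ref{Conv} it remains to construct such an extension locally and formally.

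\subsubsection{The local formal model.}

Let $X$ be a polydisk and $D=\{t_1\cdots t_r=0\}$. Number the strips according to these branches. Let $h_1,\dots,h_r$ be the commuting holonomies around the branches.

The groups of jets are linear algebraic groups, and their Jordan decompositions are compatible. So formally $h_j=\sigma_j\circ\exp(2\pi iN_j)$, where $\sigma_j$ is semisimple and $N_j$ is a formal vector field with nilpotent linear part. All the $\sigma_j$ and $N_j$ commute.

The $\sigma_j$ act on each space of jets of functions as commuting diagonalizable operators. Hence there are formal coordinates made of joint eigenfunctions. In them $\sigma_j=e^{2\pi iL_j}$, with $L_j=\mathrm{diag}(\lambda_{j1},\dots,\lambda_{jn})$ and $\lambda_{ji}$ in the $j$-th strip. Put $t^L=\prod_jt_j^{L_j}$ and consider
\be\label{model}
dz=\sum_{j=1}^r\Big(L_jz+t^LN_j(t^{-L}z)\Big)\frac{dt_j}{t_j}.
\ee
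Its general solution is $z=t^L\exp\big(\sum_j(\log t_j)N_j\big)(c)$. A turn around $t_j=0$ replaces $c$ by $h_j(c)$. So (\ref{model}) is integrable and formally isomorphic to $\cL_\rho$ outside $D$.

A monomial $z^\alpha\partial_{z_i}$ of $N_j$ appears in (\ref{model}) multiplied by $\prod_pt_p^{\nu_p}$, where $\nu_p=\lambda_{pi}-\sum_e\alpha_e\lambda_{pe}$. Since $N_j$ commutes with $\sigma_p$, the number $\nu_p$ is an integer. By (\ref{ineq}) it is nonnegative. Hence (\ref{model}) is logarithmic.

For $|\alpha|=1$ we have $|\Re\nu_p|<1$, so $\nu_p=0$. The residue along $t_j=0$ is therefore the sum of $L_j$ and a nilpotent matrix commuting with it. The exponents are the $\lambda_{ji}$, and Theorem~\ref{NC} is proved. \qed

\subsection{Proof of Theorem \ref{Arb}.}

\subsubsection{Reduction to a local formal problem.}

In case (i), condition (\ref{nonres}) holds with $k=0$, since $\Re(\lambda_j-l\lambda_j)\ge0$.

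In case (ii), let $R$ bound the moduli of the exponents of $E$ along the finitely many components which meet $\overline{X'}$. Let $N>3R$. The exponents of $E(-ND)$ have negative real parts. They satisfy (\ref{nonres}) with $k=1$, since $(l-1)N-(l+1)R>0$ for $l\ge2$.

As in \S\ref{uniq}, Lemmas~\ref{Morph} and \ref{Max} give uniqueness, and local formal extensions glue. By Theorem~\ref{Conv} it suffices to construct a formal extension over a small ball $B$ around each point. In case (ii) finitely many balls are needed, so the lower bound on $N$ may depend on $B$.

Let $y$ be a linear chart of $E$ over $B$. In case (i) define $E$ over $B$ by $dy=y\sum\lambda_i\,df_i/f_i$. Here the $f_i$ are equations of the components of $D\cap B$, with their assigned exponents. This equation has holonomy $\rho_1$, because a character of $\pi_1(B\setminus D)$ is determined by its values on meridians.

\subsubsection{Comparison on a resolution.}

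Let $\pi:\tilde B\to B$ be a resolution as in \S\ref{AppClass}(a). Theorem~\ref{NC} gives an extension of $\rho$ over $\tilde B$, with charts $z_a$, transitions $g_{ab}$ and linear part $\tilde E$. Outside $\pi^{-1}(D)$ the bundles $\tilde E$ and $\pi^*E$ are identified, say by $z_a=M_a(x)y$. We write $f$ for $f\circ\pi$. We claim that, after shrinking $B$, there is $p\ge0$ such that
\be\label{poles}
f^pM_a\ \mbox{ and }\ f^pM_a^{-1}\ \mbox{ are holomorphic for all }a .
\ee

In case (i), $\pi^*E$ is logarithmic. Its exponents are nonzero combinations of the $\lambda_i$ with nonnegative integer coefficients, so they have negative real parts. Choose strips (\ref{strip}) containing them. Then $\tilde E=\pi^*E$ by \S\ref{uniq}, and we take $p=N=0$.

In case (ii), use the strips $a_j=-1$. Near smooth points of $D$ the matrix $M_a^{-1}$ is a single-valued solution of a Fuchsian system. As in the proof of Lemma~\ref{Morph}, it is meromorphic there, with pole order bounded in terms of the exponents. By Hartogs' theorem, every section of $\tilde E$ over $\tilde B$ is then a meromorphic section of $E$ over $B$.

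The sheaf $\pi_*\tilde E$ is coherent of generic rank $n$, so it has $n$ generically independent sections over $B$. Writing them in the charts $z_a$ and $y$ expresses $M_a$ as a quotient of two meromorphic matrices. Thus $M_a^{\pm1}$ are meromorphic, with poles only on $\pi^{-1}(D)$. Since $\pi$ is proper, (\ref{poles}) follows.

\subsubsection{Descent.}

Let $N\ge3p$, and define new variables by $z_a=f^NM_aw_a$. The transitions become
$$w_a=f^{-N}M_a^{-1}g_{ab}(x,f^NM_bw_b)=w_b+O(2).$$
By (\ref{poles}), the term of degree $k\ge2$ is $f^{k(N-p)-N-p}$ times a holomorphic term, and this power of $f$ is nonnegative. So the $w_a$ are charts of a formal bundle over $\tilde B$.

The same count shows that the nonlinear terms of the system remain logarithmic in the charts $w_a$. The linear part is that of $E(-ND)$, in the chart $f^{-N}y$.

If the transitions are the identity up to degree $k-1$, their terms of degree $k$ form an additive cocycle. Since $H^1(\tilde B,\cO)=0$, these terms can be removed by changes $w_a\mapsto w_a+O(k)$. By induction we get a single formal chart $w$ over $\tilde B$.

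In the chart $w$ the coefficients of the system are holomorphic $1$-forms on $B\setminus D$. They are logarithmic at the smooth points of $D$, since $\pi$ is an isomorphism there. So $w$ defines a formal extension over $B$ with the required linear part. This proves (i) and (ii).

\subsubsection{Part (iii).}

The linear part of an extension of $\rho$ is a linear extension of $\rho_1$. The converse is (ii) with $X'=X$.

Let $m\le2$. Over $X\setminus\Sigma$ take the linear part of the extension given by Theorem~\ref{NC} with all $a_j=-1$. Near a point of $\Sigma$ this vector bundle is the restriction of the coherent sheaf $\pi_*\tilde E$. The double dual of this sheaf is reflexive, hence locally free on a smooth surface. It extends the vector bundle across the point, and the connection is logarithmic in the sense of \S\ref{Setting}. \qed

\subsection{Proofs of Theorem \ref{Alg} and Corollary \ref{Proj}.}

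The next lemma is an application of Grauert's methods \cite{Gr62}.

\begin{Lemma}\label{Lin}
Let $Y$ be a bundle over a compact $X$, with linear part $E$. Suppose that $E$ is Griffiths negative and that $H^1(X,S^kE^*\otimes E)=0$ for all $k\ge2$. Then $Y$ is isomorphic to the germ of $E$ along its zero section.
\end{Lemma}

\begin{proof}
Let $\cI$ be the ideal of $X$ in $Y$, and let $E_Y$ be the pull-back of $E$ to $Y$. By \S\ref{AppClass}(c) there is a proper map $\kappa$ which contracts $X$ to a point.

The sheaves $(\cI^2/\cI^k)\otimes E_Y$ are successive extensions of the sheaves $S^lE^*\otimes E$ with $l\ge2$, so their first cohomology vanishes. The powers of $\cI$ are cofinal with those of the ideal generated by the maximal ideal of the point. By \S\ref{AppClass}(b), $R^1\kappa_*(\cI^2\otimes E_Y)$ vanishes at the point.

Hence the identity, viewed as a section of $(\cI/\cI^2)\otimes E_Y=E^*\otimes E$, lifts to a section of $\cI\otimes E_Y$ near $X$. This section is a fibre map $Y\to E$ whose linear part is the identity.
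\end{proof}

\noindent{\bf Proof of Theorem \ref{Alg}.}
Let $H$ be an ample effective divisor supported in $D$, with local equations $f_a$. Take an extension with linear part $E$. The substitutions $z_a=f_a^Nw_a$ give an extension with linear part $E_N=E(-NH)$, which is Griffiths negative for large $N$. We have
$$S^kE_N^*\otimes E_N=S^kE^*\otimes E\otimes\cO\big(N(k-1)H\big).$$

Fix a Hermitian metric on $E$, and one on $\cO(H)$ with positive curvature $\Theta$. The bundle $S^kE^*$ is an orthogonal summand of $(E^*)^{\otimes k}$. So the curvature of $K_X^{-1}\otimes S^kE^*\otimes E$ is at least $-C(k+2)\Theta$ in the sense of Nakano, with $C$ independent of $k$. For $N>4C$, Nakano's theorem gives the vanishing required in Lemma~\ref{Lin} for all $k\ge2$ at once.

The system therefore lives on $E_N$. This bundle is algebraic, and the terms $\omega_k$ are rational, by Serre's GAGA theorem. \qed

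\medskip
\noindent{\bf Proof of Corollary \ref{Proj}.}
Take the extension given by Theorem~\ref{Arb}(i). By the residue formula on a generic line, its linear part has degree $\sum\lambda_j\deg D_j=-1$. Since $H^1(\PP^m,\cO(k-1))=0$ for $k\ge2$, Lemma~\ref{Lin} identifies the bundle with the germ of $\cO(-1)$. This is the blow-up of $(\CC^{m+1},0)$.

We obtain a foliation on a punctured ball. The ratios of the coefficients of its defining form are meromorphic functions there. They extend to the origin by Levi's theorem, and so does the foliation. \qed

\section{Appendices}

\subsection{The strip cannot be moved to the right.}\label{AppStrip}

Let $X$ be a disk, $D=\{0\}$, $n=1$ and $a>-1$. The interval $[a,a+1)$ contains an open interval of positive numbers. By Cremer's theorem it contains an irrational $\lambda>0$ for which some germ $h$ with multiplier $e^{2\pi i\lambda}$ is not linearizable.

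An extension of $h$ with exponent in the strip would be given by a vector field $t\partial_t+(\lambda z+\cdots)\partial_z$. By Poincar\'e's theorem this field is linearizable, and then so is $h$, a contradiction. Thus Theorem~\ref{NC} fails for $a>-1$.

Since $h$ is formally linearizable, $t\,dz/dt=\lambda z$ is a formal extension of it. So the sign condition in Theorem~\ref{Conv} cannot be dropped either.

\subsection{Three concurrent lines.}\label{AppLines}

On a ball $B\subset\CC^2$ centered at $0$ let $f=xy(x-y)$ and $D=\{f=0\}$. Consider on $B\setminus D$ the system
$$dz_1=-\frac{13}{15}\,\frac{df}{f}\,z_1+\eta\,z_2^2,\qquad dz_2=-\frac1{10}\,\frac{df}{f}\,z_2,\qquad\eta=\frac{x\,dy-y\,dx}{xf}.$$
With $u=y/x$ we have $f^{2/3}\eta=(u(1-u))^{-1/3}du$. This form is closed, so the system is integrable. We show that its holonomy has no extension with exponents in $-1\le\Re\lambda<0$.

Suppose that it has one. By Lemma~\ref{Morph}, applied to the linear parts, the extension has the same linear part as the system above. Compare the coefficients of $z_2^2$ in the first equation. On a smaller ball this gives a function $\varphi$, holomorphic outside $D$, such that
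$$\eta'=\eta+d\varphi+\frac23\,\varphi\,\frac{df}{f}$$
is logarithmic.

Take homogeneous components of degree $-2$, by averaging over the circle action. The component of $\eta'$ is $(\alpha\,dx+\beta\,dy)/f$ with constant $\alpha,\beta$. The numerator must restrict to zero on all three lines, so it vanishes. The component of $\varphi$ is $x^{-2}\psi(u)$, with $\psi$ holomorphic on $\CC\setminus\{0,1\}$. Hence
$$(u(1-u))^{-1/3}du=-d\big((u(1-u))^{2/3}\psi(u)\big).$$
The right side has integral zero over a Pochhammer contour around $0$ and $1$. The integral of the left side is a nonzero multiple of $\Gamma(2/3)^2/\Gamma(4/3)$, a contradiction. Eulerian integrals obstruct linearization of perturbed Fuchsian equations in the same way, see \cite{Costin}.

\subsection{Classical theorems used in the proofs.}\label{AppClass}

\

(a) {\em Resolution} \cite{BM}. Every point of $X$ has a neighborhood $B$, which may be taken to be a ball, and a finite composition $\pi:\tilde B\to B$ of blow-ups with smooth centers, such that $\pi$ is an isomorphism over $B\setminus\Sigma$ and $\pi^{-1}(D)$ has normal crossings. For such a composition $R^i\pi_*\cO=0$ for $i>0$ and $\pi_*\cO=\cO$, so $H^1(\tilde B,\cO)=0$.

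(b) {\em Direct images} \cite{Gr60}. If $\kappa$ is a proper holomorphic map and $\mathcal F$ is coherent, then $R^i\kappa_*\mathcal F$ is coherent. The completion of its stalk at a point with maximal ideal $\mathfrak m$ is the inverse limit of the spaces $H^i(\mathcal F/\mathfrak m^k\mathcal F)$.

(c) {\em Contraction} \cite{Gr62}. A compact connected submanifold of positive dimension with Griffiths negative normal bundle has a neighborhood with a proper holomorphic map which contracts the submanifold to a point and is an isomorphism elsewhere.

(d) {\em Vanishing} \cite{Nakano}. If $V$ is Nakano positive on a projective manifold $X$, then $H^i(X,K_X\otimes V)=0$ for $i\ge1$.

\end{document}
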